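\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{esint}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title[Necessity of the Osgood-Sobolev condition]
{Necessity of the Osgood-Sobolev condition and sharp regularity thresholds for the transport equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
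We prove a converse to the well-posedness theory for Osgood-Sobolev vector fields. Suppose that a class of divergence-free vector fields is defined by prescribing the distribution of their pointwise moduli of continuity. Then either the class consists of Osgood-Sobolev vector fields, or it contains a vector field with non-unique bounded solutions and anomalous dissipation. With the same construction we determine exactly which $L^p$ moduli of continuity, $p>1$, and which Besov spaces $B^\omega_{p,q}$, $(p,q)\neq(\infty,\infty)$, guarantee well-posedness. For $L^p$ moduli with $p<\infty$, Osgood's condition is not sufficient. It is replaced by a different integral test, which also gives the optimal mixing rate.
\end{abstract}

\maketitle

\section{Introduction}
Let $d\geq2$ and let $b\colon[0,T]\times\T^d\to\R^d$ be bounded and divergence-free. We ask how much spatial regularity of $b$ is needed for the well-posedness of
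\begin{equation}\label{eq:TE}\tag{TE}
\left\{
\begin{array}{ll}
\partial_t\rho+b\cdot\nabla\rho=0 & \text{in }(0,T)\times\T^d,\\
\rho(0,\cdot)=\rho_0 & \text{in }\T^d.
\end{array}
\right.
\end{equation}
Solutions are always bounded, distributional and weakly continuous in time. For $\kappa>0$, we write $\rho^\kappa$ for the solution of the same problem with $\kappa\Delta\rho^\kappa$ on the right-hand side.

A \emph{modulus} is a continuous, concave, nondecreasing function $\omega\colon[0,\infty)\to[0,\infty)$ that vanishes exactly at $0$. It is \emph{Osgood} if $\int_0^1ds/\omega(s)=\infty$. Osgood continuity and the Sobolev regularity of DiPerna and Lions \cite{DL89} are both special cases of the \emph{Osgood-Sobolev condition}
\begin{equation}\label{eq:OS}
|b(t,x)-b(t,y)|\leq\big(g(t,x)+g(t,y)\big)\,\omega(\dist(x,y)),\qquad g\in L^1_tL^p_x,\quad\omega\text{ Osgood},
\end{equation}
where $\dist$ is the distance on $\T^d$ and $p\geq1$. Li and Luo \cite{LL15} constructed a unique regular Lagrangian flow under \eqref{eq:OS}. De Philippis and Franchi \cite{DF26} developed the Eulerian theory for $p>1$, and Franchi and Johansson \cite{FJ26} showed that it includes vector fields whose DiPerna-Lions commutators are unbounded. Well-posedness therefore persists beyond the commutator method. The purpose of this paper is to find where it stops.

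\begin{defn}\label{def:posed}
Consider the following properties of $b$.
\begin{itemize}
\item[(U)] For every $\rho_0\in L^\infty$, \eqref{eq:TE} has exactly one solution.
\item[(R)] Every solution is renormalised: $F(\rho)$ solves \eqref{eq:TE} with datum $F(\rho_0)$ for all $F\in C^1(\R)$.
\item[(D)] For every $\rho_0\in L^\infty$, $\kappa\int_0^T\|\nabla\rho^\kappa\|_{L^2}^2\,dt\to0$ as $\kappa\to0$.
\end{itemize}
A set $\mathcal X$ of vector fields on $\T^d$ is \emph{well-posed} if all three hold for every bounded divergence-free $b$ such that $b(t,\cdot)\in A(t)\mathcal X$ for a.e.\ $t$, with $A\in L^1(0,T)$. It is \emph{ill-posed} if there is a bounded divergence-free $b$, with $b(t,\cdot)\in A\mathcal X$ for all $t$ and a constant $A$, for which all three fail for a smooth initial datum. For a semi-normed space, these terms refer to its unit ball.
\end{defn}

\subsection{Necessity of the Osgood-Sobolev condition}
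In \eqref{eq:OS}, the moduli of continuity at different points are multiples of one function. We now let them be arbitrary, and prescribe only their distribution. Let $\Omega=(\Omega_\xi)_{\xi\in(0,1)}$ be a family of moduli, with $\Omega_\xi(s)$ Borel in $(\xi,s)$. Since our vector fields are bounded, we assume $\Omega_\xi\leq1$. Let $\mathcal M(\Omega)$ be the set of vector fields $f$ for which there is a measure-preserving map $\sigma\colon\T^d\to(0,1)$ such that
\begin{equation}\label{eq:MOmega}
|f(x)-f(y)|\leq\Omega_{\sigma(x)}(\dist(x,y))+\Omega_{\sigma(y)}(\dist(x,y))
\end{equation}
for all $x,y$ outside a null set. Our main result is that no hypothesis of this form goes beyond \eqref{eq:OS}.

\begin{thm}\label{thm:main}
If there is an Osgood modulus $\omega$ such that
\begin{equation}\label{eq:domination}
\int_0^1\sup_{s>0}\frac{\Omega_\xi(s)}{\omega(s)}\,d\xi<\infty,
\end{equation}
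then $\mathcal M(\Omega)$ is well-posed. Otherwise, $\mathcal M(\Omega)$ is ill-posed.
\end{thm}

The new assertion is the second one, and we prove it in Section~\ref{sec:construction}. When \eqref{eq:domination} fails, a minimax argument assigns to each scale a portion of $(0,1)$ on which $\Omega$ allows a large gradient at that scale. We then build a cascade of randomly placed vortices and run it with a delay that depends on the position. At any given time, each scale is active only in a thin zone whose measure equals that of its portion.

Two examples illustrate the statement. If $\Omega_\xi$ does not depend on $\xi$, it says that Osgood's condition is sharp for continuous vector fields, as proved in \cite{LLT26}. If $\Omega_\xi(s)=\min\{s/\xi,1\}$, the integrand in \eqref{eq:domination} is at least $1/\omega(\xi)$, so $\mathcal M(\Omega)$ is ill-posed. This is the family that the weak-type maximal inequality provides for a bounded BV vector field. Thus Ambrosio's theorem \cite{Amb04} depends on more than the distribution of pointwise moduli.

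\subsection{The sharp Osgood criterion in \texorpdfstring{$L^p$}{Lp}}
The usual way to impose a modulus of continuity in $L^p$ is through translations. This gives the Nikolskii space $\dot N^{\omega,p}$, with semi-norm
\[
\|f\|_{\dot N^{\omega,p}}:=\sup_{0<|h|\leq1}\frac{\|f(\cdot+h)-f\|_{L^p}}{\omega(|h|)}.
\]
Here the threshold depends on $p$. We write $p'$ for the conjugate exponent.

\begin{thm}\label{thm:Lp}
Let $1<p\leq\infty$ and let $\omega$ be a modulus. If
\begin{equation}\label{eq:test}
\int_0^{1/2}\left(\frac{s\log(1/s)}{\omega(s)}\right)^{p'}\frac{ds}{s\log(1/s)}=\infty,
\end{equation}
then $\dot N^{\omega,p}$ is well-posed. Otherwise, it is ill-posed.
\end{thm}

For $p=\infty$, \eqref{eq:test} is Osgood's condition. For finite $p$ it is strictly stronger. For instance, a modulus equal to $s\log(1/s)(\log\log(1/s))^a$ near $0$ is Osgood for $a\leq1$, but it satisfies \eqref{eq:test} only for $a\leq1-1/p$.

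We next consider Besov spaces. With $f_k$ the Littlewood-Paley blocks of $f$, set
\[
\|f\|_{B^\omega_{p,q}}:=\left\|\left(\frac{\|f_k\|_{L^p}}{\omega(2^{-k})}\right)_{k\geq1}\right\|_{\ell^q}.
\]
For these spaces only, we make the same mild assumption as \cite{DF26,FJ26}: for some $C>0$ and $\nu\in(0,1)$,
\begin{equation}\label{eq:technical}
\omega(\theta s)\leq C\theta^\nu\omega(s)\qquad\forall\,\theta,s\in(0,1].
\end{equation}

\begin{thm}\label{thm:Besov}
Let $1\leq p,q\leq\infty$ and let $\omega$ satisfy \eqref{eq:technical}. Define
\begin{equation}\label{eq:exponents}
\beta:=\left(\frac1{\min\{p,2\}}-\frac1q\right)_+,\qquad\frac1r:=1-\left(\frac1p-\frac1q\right)_+ .
\end{equation}
The space $B^\omega_{p,q}$ is ill-posed if
\begin{equation}\label{eq:Besovtest}
\frac{s\log^{1-\beta}(1/s)}{\omega(s)}\in L^r\left(\Big(0,\frac12\Big),\frac{ds}{s\log(1/s)}\right).
\end{equation}
If \eqref{eq:Besovtest} fails and $(p,q)\neq(\infty,\infty)$, it is well-posed. For $p=q=\infty$, it is well-posed if \eqref{eq:Besovtest} fails with some exponent $r>1$ in place of $r=1$.
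\end{thm}

Consider the moduli $\omega_\alpha$ equal to $s\log^\alpha(1/s)$ near $0$, with $\alpha\geq0$. For these the classification is complete: $B^{\omega_\alpha}_{p,q}$ is well-posed if and only if $\alpha\leq1-\beta$ and $(p,q)\neq(1,\infty)$. In particular, the threshold in the H\"older-Zygmund scale $p=q=\infty$ is $\alpha=1/2$.

Both theorems are proved in Section~\ref{sec:sharp}, where well-posedness is obtained by embedding into an Osgood-Sobolev space. Hence the conclusion of Theorem~\ref{thm:main} holds in these scales too. Apart from the case $B^\omega_{\infty,\infty}$, where we leave the small gap stated above, each of these spaces is well-posed exactly when it embeds into a space defined by \eqref{eq:OS}.

\subsection{Sharp bounds on mixing}
The rate at which the integral in \eqref{eq:test} diverges determines how fast a scalar can be mixed. Set
\[
\Gamma(N):=\left(\sum_{k=1}^N\frac1k\left(\frac{k}{2^k\omega(2^{-k})}\right)^{p'}\right)^{1/p'},\qquad\Phi(u):=2^{-\min\{N\geq1\,:\,\Gamma(N)\geq u\}}.
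\]

\begin{thm}\label{thm:mixing}
Let $1<p<\infty$ and let $\omega$ satisfy \eqref{eq:test}.
\begin{enumerate}
\item[a)] For every mean-zero $0\neq\rho_0\in L^\infty$ there is $C=C(\rho_0,\omega,p)$ such that, for every bounded divergence-free $b\in L^1_t\dot N^{\omega,p}_x$ and every $t$,
\[
\|\rho(t,\cdot)\|_{\dot H^{-1}}\geq\frac1C\,\Phi\left(C+C\int_0^t\|b(s,\cdot)\|_{\dot N^{\omega,p}}\,ds\right).
\]
\item[b)] There are a mean-zero $0\neq\rho_0\in L^\infty\cap\operatorname{BV}$, a constant $C$, and a bounded divergence-free $b\in L^\infty([0,\infty);\dot N^{\omega,p})$ such that $\|\rho(t,\cdot)\|_{\dot H^{-1}}\leq C\,\Phi(t/C)$ for all $t\geq0$.
\end{enumerate}
\end{thm}

For $\omega_\alpha$ with $\alpha<1$, $\log(1/\Phi(t))$ is comparable to $t^{1/(1-\alpha)}$, as it is under \eqref{eq:OS} by \cite[Theorem 1.3]{FJ26}. For the log-Lipschitz modulus the two settings differ. Up to constants in the exponents, the optimal rate is $\exp(-\exp t)$ under \eqref{eq:OS}, and $\exp(-\exp(t^{p'}))$ in $\dot N^{\omega_1,p}$.

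\subsection{Connections to previous literature}
\begin{itemize}
\item \textbf{Sharpness of Osgood's condition.} Cascades that reach infinitely small scales in finite time go back to Aizenman \cite{Aiz78} and Depauw \cite{Dep03}. The results closest to Theorem~\ref{thm:main} concern a uniform modulus. Colombo and Kumar \cite{CK26} proved non-uniqueness for every non-Osgood modulus. Liss, Luan and Tan \cite{LLT26} obtained anomalous dissipation and non-uniqueness of bounded solutions in the same generality; see also \cite{EL24}.
\item \textbf{Other thresholds.} Commutator estimates for Besov vector fields appear in \cite{BJ19}. For Sobolev vector fields, the threshold in the integrability of $\rho$ is determined in \cite{BCK,Huy26}. The construction in \cite{BCK} also exploits asynchronous motion of different parts of the domain.
\item \textbf{Random flows.} A negative power of the distance between two particles is a classical Lyapunov function for random flows \cite{BS88}, and it underlies the proofs of exponential mixing in \cite{BBP22,BCG23}. We use it for a sequence of flows whose scale changes at every step. The passage from particle separation to dissipation follows \cite{DE17}.
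\item \textbf{$L^1$ moduli and Bressan's mixing conjecture.} The case $p=1$ is included in Theorem~\ref{thm:Besov}, but we do not determine the threshold for $\dot N^{\omega,1}$. For $\omega(s)=s$ this space is BV, and Theorem~\ref{thm:mixing}~a) would become a form of Bressan's conjecture. That conjecture holds for $p>1$ \cite{CD08} and was disproved for $p=1$ by Bou-Rabee and Cooperman \cite{BC26}.
\end{itemize}

\section{Preliminaries}
The constants implicit in $\lesssim$ and $\sim$ may depend on the dimension and on the fixed class of vector fields, but never on the scale.

\subsection{Regularity norms}
For a modulus $\omega$, put $w_k:=2^k\omega(2^{-k})$. By concavity and monotonicity, $w_k$ is nondecreasing and
\begin{equation}\label{eq:concave}
w_k\min\{s,2^{-k}\}\leq\omega(s)\leq w_k(s+2^{-k})\qquad\forall\,s\geq0.
\end{equation}
For a positive nondecreasing sequence $(\lambda_k)_{k\geq1}$ and $N\in\N\cup\{\infty\}$, set
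\[
\Gamma_r(\lambda,N):=\Big(\sum_{k\leq N}\frac1k\Big(\frac k{\lambda_k}\Big)^r\Big)^{1/r},\qquad\Gamma_\infty(\lambda,N):=\sup_{k\leq N}\frac k{\lambda_k}.
\]
Then \eqref{eq:test} means $\Gamma_{p'}(w,\infty)=\infty$, and \eqref{eq:Besovtest} means $\Gamma_r(\lambda,\infty)<\infty$ with $\lambda_k=k^\beta w_k$. The quantity $\Gamma_r(\lambda,N)$ is the Lorentz $\ell^{1,r}$ quasi-norm of $(1/\lambda_k)_{k\leq N}$. It can be computed from the distribution function \cite[Proposition 1.4.9]{Gra14}:
\begin{equation}\label{eq:Lorentz}
\Gamma_r(\lambda,N)\sim\big\|(2^{-n}K_n)_{n\in\Z}\big\|_{\ell^r},\qquad K_n:=\#\{k\leq N:\lambda_k<2^n\}.
\end{equation}
Grouping the indices dyadically also gives
\begin{equation}\label{eq:condensation}
\Gamma_r(\lambda,\infty)\sim\big\|(2^n/\lambda_{2^n})_{n\geq0}\big\|_{\ell^r}.
\end{equation}

We write $f=\sum_{k\geq0}f_k$ for the Littlewood-Paley decomposition, where $f_0$ is the mean and $f_k$ has frequencies of size about $2^k$, and we set $f_K^\leq:=\sum_{k\leq K}f_k$.

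\begin{lem}\label{lem:LP}
\begin{enumerate}
\item[a)] Let $1\leq p<\infty$ and $K\geq1$. There is a function $g$ such that $|f^\leq_K(x)-f^\leq_K(y)|\leq(g(x)+g(y))\,\dist(x,y)$ and
\[
\|g\|_{L^p}\lesssim\big\|(2^k\|f_k\|_{L^p})_{1\leq k\leq K}\big\|_{\ell^{\min\{p,2\}}}.
\]
\item[b)] Let $1\leq p,q\leq\infty$ and assume \eqref{eq:technical}. If $f=\sum_{i\geq1}f^{(i)}$ and $2^i\|f^{(i)}\|_{L^p}+2^{-i}\|\nabla^2f^{(i)}\|_{L^p}\leq\eta_i$, then $\|f\|_{B^\omega_{p,q}}\lesssim\|(\eta_i/w_i)_i\|_{\ell^q}$.
\end{enumerate}
\end{lem}

\begin{proof}
a) For $p>1$, take for $g$ a multiple of the maximal function of $|\nabla f_K^\leq|$, as in \cite{Haj96}, and use the Littlewood-Paley theorem. For $p=1$, take
\[
g(x)=\sum_{k=1}^K\Big(\sup_{B(x,2^{-k})}|\nabla f_k|+2^k|f_k(x)|\Big).
\]
The $k$-th term has $L^1$ norm $\lesssim2^k\|f_k\|_{L^1}$, because $2^{-k}\nabla f_k$ is the convolution of $f_k$ with a Schwartz kernel at scale $2^{-k}$.

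b) Bernstein's inequalities give $2^k\|f_k\|_{L^p}\lesssim\sum_i2^{-|i-k|}\eta_i$, and \eqref{eq:technical} gives $w_i/w_k\lesssim2^{(1-\nu)|i-k|}$. The claim follows from Young's inequality.
\end{proof}

\subsection{Osgood-Sobolev spaces}
Let $\omega$ be continuous and nondecreasing on $[0,\infty)$ and positive on $(0,\infty)$. We denote by $\|f\|_{\dot M^{\omega,p}}$ the infimum of $\|g\|_{L^p}$ over all $g\geq0$ such that $|f(x)-f(y)|\leq(g(x)+g(y))\,\omega(\dist(x,y))$ outside a null set. The next statement combines the estimate of \cite{CD08,LL15} with the superposition principle. Since we need $p=1$, which is not covered by \cite{DF26}, we recall the argument in Appendix~\ref{app}.

\begin{prop}\label{prop:WP}
Let $b$ be bounded and divergence-free, with $\|b(t,\cdot)\|_{\dot M^{\omega,1}}\leq A(t)$ for a.e.\ $t$ and $A\in L^1(0,T)$.
\begin{enumerate}
\item[a)] Let $X,Y$ be random integral curves of $b$ such that $X_t$ and $Y_t$ have densities bounded by $L$ for all $t$. Then
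\[
\E\left|\int_{\dist(X_0,Y_0)}^{\dist(X_t,Y_t)}\frac{ds}{\omega(s)}\right|\leq2L\int_0^tA(s)\,ds.
\]
\item[b)] If $\omega$ is an Osgood modulus, then \textup{(U)}, \textup{(R)} and \textup{(D)} hold. Moreover, the solutions for the mollified vector fields converge to $\rho$ in $L^2$ at every time.
\end{enumerate}
\end{prop}

We will build Osgood moduli as follows. For a bounded nonzero sequence $v_k\geq0$, $k\geq1$, define
\[
\omega_v(s):=\inf_{k\,:\,v_k>0}\frac{s+2^{-k}}{v_k}.
\]
This function is concave and nondecreasing, and $\omega_v(s)\leq2s/v_k$ on $[2^{-k},2^{1-k}]$. Therefore
\begin{equation}\label{eq:omegav}
\omega_v(s)\geq\frac s{\sup_kv_k},\qquad\int_{2^{-N}}^1\frac{ds}{\omega_v(s)}\geq\frac13\sum_{k\leq N}v_k .
\end{equation}
In particular, $\omega_v$ is an Osgood modulus whenever $\sum_kv_k=\infty$.

\subsection{Mixing vector fields}
Let $Q=(0,1)^2$ and let $D$ be the disc of radius $1/4$ with the same centre. Let $\bar\rho$ be the $\Z^2$-periodic function equal to $\mathbf 1_D-|D|$ on $Q$. The pinching flow of Alberti, Crippa and Mazzucato \cite[Section 5]{ACM19}, stated in \cite[Lemma 2.4]{FJ26}, turns $D$ into the four discs of radius $1/8$ centred in the quarters of $Q$. Applying it in $Q$ and then in each quarter gives the following lemma, which is used only for Theorem~\ref{thm:mixing}~b).

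\begin{lem}\label{lem:ACM}
There is a bounded divergence-free $U\colon[0,1]\times\R^2\to\R^2$, vanishing outside $Q$ and belonging to $L^\infty([0,1];W^{1,p}(\R^2))$ for all $p<\infty$, that transports $\bar\rho\,\mathbf 1_Q$ at time $0$ to $\bar\rho(4\,\cdot)\mathbf 1_Q$ at time $1$.
\end{lem}

\section{Ill-posedness beyond the Osgood-Sobolev condition}\label{sec:construction}
All constructions take place on $\T^2$. For $d>2$, we extend the vector fields and solutions so that they do not depend on the remaining variables.

\subsection{Building blocks}
Fix $\chi\in C_c^\infty((1/16,1/4))$ with $\chi=1$ on $[1/8,3/16]$. For an integer $J\geq1$ and a length $\ell$ with $1/\ell\in\N$, define on $\R^2$
\[
u_{\ell,J}(x):=\alpha_J(|x|/\ell)\,x^\perp,\qquad\alpha_J(s):=\frac{\chi(s)}{\sqrt J}\sum_{j=1}^J2^{-j}\sin(2^{j+4}\pi s).
\]
We call a translate of $u_{\ell,J}$ a \emph{vortex}. It is smooth, divergence-free and supported in a disc of radius $\ell/4$, and its flow rotates each circle rigidly. If $u^j_{\ell,J}$ is the contribution of the $j$-th term of the sum, then
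\begin{equation}\label{eq:modes}
\|\nabla^mu^j_{\ell,J}\|_{L^\infty}\lesssim J^{-1/2}(2^{-j}\ell)^{1-m},\qquad m=0,1,2.
\end{equation}
The case $J=1$ is enough for Theorems~\ref{thm:main} and~\ref{thm:Lp}. For large $J$, each mode has a small gradient while their sum still shears by an amount of order one. This is needed for Besov spaces with $p,q>2$.

For $y\in\T^2$, the \emph{layer} with shift $y$ consists of the vortices centred at the points $z\in y+\ell\Z^2$. Let $T_y$ be the product of their time-one maps. Given $\eta\leq\ell/4$, an \emph{$\eta$-perturbation} of $T_y$ is obtained by using instead the time-one maps of $u_{\ell,J}(x-z+\zeta_z(t))$, where $|\zeta_z(t)|\leq\eta$. These maps still have disjoint supports.

\begin{lem}\label{lem:layer}
There are universal constants $\gamma\in(0,1)$ and $C_0\geq3$ with the following property. Put $\Lambda:=2^J/\ell$. Let $y$ be uniformly distributed on $\T^2$, and let $\widetilde T_y$ be a $\Lambda^{-C_0}$-perturbation of $T_y$ depending measurably on $y$. Then, for all $x\neq x'$,
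\begin{equation}\label{eq:Lyapunov}
\E\,\frac1{\dist(\widetilde T_y^{-1}x,\widetilde T_y^{-1}x')}\leq\frac\gamma{\dist(x,x')}+\Lambda^{C_0}.
\end{equation}
\end{lem}

\begin{proof}
Write $S=T_y^{-1}$ and $\widetilde S=\widetilde T_y^{-1}$. We first show that there is a universal $\gamma\in(0,1)$ such that
\begin{equation}\label{eq:linear}
\E\,|DS(x)h|^{-1}\leq\gamma^2|h|^{-1}\qquad\forall\,x\in\T^2,\ h\neq0.
\end{equation}
For $a\in\R$, let $L_a(\theta_1,\theta_2)=(\theta_1,\theta_2+a\theta_1)$ and $m(a)=\fint_{\mathbb S^1}|L_a\theta|^{-1}d\theta$. Since $L_a$ preserves area, $\fint_{\mathbb S^1}|L_a\theta|^{-2}d\theta=1$. The Cauchy-Schwarz inequality gives $m(a)<1=m(0)$ for $a\neq0$. The same identity gives uniform integrability, so $m(a)\to0$ as $|a|\to\infty$. As $m$ is continuous, $\sup_{|a|\geq c}m(a)<1$ for every $c>0$.

Let $z$ be the centre nearest to $x$. Then $x-z$ is uniformly distributed in a square of side $\ell$. Writing $x-z=\ell se$ with $|e|=1$, we have
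\[
|DS(x)h|=\big|h-s\alpha_J'(s)(e\cdot h)e^\perp\big|.
\]
Averaging first in $e$ shows that
\[
|h|\,\E\,|DS(x)h|^{-1}=1-2\pi\int_0^{1/4}\big(1-m(s\alpha_J'(s))\big)s\,ds.
\]
On $[1/8,3/16]$ we have $\alpha'_J(s)=16\pi J^{-1/2}\sum_{j=1}^J\cos(2^{j+4}\pi s)$. The second moment of this lacunary sum on that interval is a positive constant, and its fourth moment is bounded independently of $J$. By the Paley-Zygmund inequality, $|s\alpha_J'(s)|\geq c$ on a subset of measure at least $c$, with $c>0$ universal. This proves \eqref{eq:linear}.

By \eqref{eq:modes}, $|\nabla u_{\ell,J}|\lesssim\sqrt J$ and $|\nabla^2u_{\ell,J}|\lesssim\Lambda$. Since $\Lambda\geq2^J\geq2$, Gr\"onwall's inequality gives a universal $C_1\geq2$ such that, for any $\eta$-perturbation, $S$ and $\widetilde S$ are $\Lambda^{C_1}$-bi-Lipschitz and
\[
\|D^2S\|_{L^\infty}\leq\Lambda^{C_1},\qquad\|D\widetilde S-DS\|_{L^\infty}\leq\Lambda^{C_1}\eta.
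\]
Lift the maps to $\R^2$ and write $x'=x+h$ with $|h|=\dist(x,x')$. Then
\[
|\widetilde S(x+h)-\widetilde S(x)-DS(x)h|\leq\Lambda^{2C_1}(\eta+|h|)\,|DS(x)h|.
\]
Choose $C_2$ with $2\cdot2^{2C_1-C_2}\leq1-\gamma$, and set $C_0=C_1+C_2$. If $|h|\leq\Lambda^{-C_2}$, the lifted images are less than $1/2$ apart and $\dist(\widetilde Sx,\widetilde Sx')\geq\gamma|DS(x)h|$. In this case \eqref{eq:Lyapunov} follows from \eqref{eq:linear}. If $|h|>\Lambda^{-C_2}$, then $\dist(\widetilde Sx,\widetilde Sx')\geq\Lambda^{-C_0}$.
\end{proof}

\subsection{The delayed cascade}
Let $(\ell_k,J_k,\delta_k)_{k\geq k_1}$ be parameters with $1/\ell_k,J_k\in\N$ and $\delta_k>0$. Assume that, for some $A\geq1$,
\begin{equation}\label{eq:parameters}
\sum_k\delta_k\leq1,\qquad\frac{\ell_k}{\delta_k}\to0,\qquad\frac{2^{J_k}}{\ell_k}\leq2^{Ak}.
\end{equation}
Let $I_k\subset[0,1)$ be consecutive half-open intervals of lengths $\delta_k$, starting at $0$. Let the \emph{delay} $\tau\colon\T^2\to[0,1]$ be either $0$ or
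\[
\tau_*(x):=2\operatorname{dist}(x_1,\Z).
\]
Note that $\tau_*$ is $2$-Lipschitz and measure-preserving. For $t\in\R$, define the pairwise disjoint \emph{zones}
\[
Z_k(t):=\{x:t-\tau(x)\in I_k\}.
\]
If $\tau=\tau_*$, then $|Z_k(t)|\leq\delta_k$. If $\tau=0$, at most one zone is nonempty.

Let $\mathcal S$ be the set of vector fields of the form
\begin{equation}\label{eq:snapshot}
f=\pm\sum_{k\geq k_1}\frac1{\delta_k}\sum_{z\in P_k}u_{\ell_k,J_k}(\cdot-z),
\end{equation}
where the sets $P_k$ are finite or empty, the vortices have pairwise disjoint supports and, for some $t$ independent of $k$, those with index $k$ are supported in $Z_k(t)$. All our ill-posedness results come from the next proposition.

\begin{prop}\label{prop:cascade}
Under \eqref{eq:parameters}, the set $\mathcal S$ is ill-posed.
\end{prop}

\begin{proof}
\emph{Step 1: the vector field.} Choose an integer $M$, and then $k_0\geq k_1$, such that
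\begin{equation}\label{eq:choiceM}
\gamma^M\leq2^{-C_0A-1},\qquad\ell_k\leq\frac{\delta_k}{6M}\quad\forall\,k\geq k_0.
\end{equation}
Divide each $I_k$, $k\geq k_0$, into $M$ equal slots. To each slot attach a layer with parameters $(\ell_k,J_k)$, whose shift is uniformly distributed and independent of all other shifts. The vortex of this layer centred at $z$ is switched on, multiplied by $3M/\delta_k$, while $t-\tau(z)$ lies in the open middle third of the slot. It therefore runs for exactly one unit of its own time. Let $b$ be the sum of all these fields on $[0,3]$. It vanishes for $t\geq2$.

Consider two vortices in different slots, with indices $k,k'$ and centres $z,z'$. If $\dist(z,z')\leq\ell_k+\ell_{k'}$, then $|\tau(z)-\tau(z')|\leq(\delta_k+\delta_{k'})/(3M)$ by \eqref{eq:choiceM}. Hence
\begin{equation}\label{eq:order}
\dist(z,z')\leq\ell_k+\ell_{k'}\ \Longrightarrow\ \text{the vortex in the earlier slot stops before the other starts.}
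\end{equation}
In particular, vortices that are active at the same time have disjoint supports. By \eqref{eq:choiceM}, a vortex with index $k$ that is active at time $t$ is supported in $Z_k(t)$. Thus $b(t,\cdot)\in3M\mathcal S$ for every $t$. Let $b^n$ be the part of $b$ with indices $k\leq n$. Since $\ell_k/\delta_k\to0$, we have $b^n\to b$ uniformly, so $b$ is bounded and divergence-free.

\smallskip
\emph{Step 2: factorisation of the flow.} For small $\kappa>0$, let $k_*\geq k_0$ be the largest integer such that
\[
\eta:=\sqrt{2\kappa}\leq2^{-C_0Ak_*}.
\]
Then $\eta\leq(2^{J_k}/\ell_k)^{-C_0}\leq\ell_k/4$ for all $k\leq k_*$. Fix $n\geq k_*$ and a continuous path $\zeta\colon[0,2]\to\R^2$ with $|\zeta|\leq\eta$. Let $\Psi$ be the flow map of $b^n(t,x+\zeta_t)$ at time $2$. We claim that
\begin{equation}\label{eq:factor}
\Psi=F\circ\widetilde T_m\circ\dots\circ\widetilde T_1,\qquad m=M(k_*-k_0+1).
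\end{equation}
Here $\widetilde T_i$ is the flow map of the $i$-th layer alone, and $F$ is the flow map of all layers after the $m$-th. Thus $\widetilde T_i$ is an $\eta$-perturbation depending only on the $i$-th shift, and $F$ is measure-preserving and independent of the first $m$ shifts.

To prove \eqref{eq:factor}, let $u$ be the translated field of one of the first $m$ layers, and let $v$ be the sum of the translated fields of all later layers. A translated vortex is supported within distance $\ell_k/4+\eta$ of its centre. If two such discs, one from $u$ and one from $v$, intersect, then \eqref{eq:order} applies. Hence $v(s,\cdot)$ vanishes on the open set $\{u(t,\cdot)\neq0\}$ whenever $s\leq t$, and the flow $\Psi^v_t$ is the identity on that set. It follows that $\Psi^v_t\circ\Psi^u_t$ has velocity $v+(\Psi^v_t)_*u=v+u$. So $\Psi^{u+v}_t=\Psi^v_t\circ\Psi^u_t$, and \eqref{eq:factor} follows by induction.

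\smallskip
\emph{Step 3: separation of particles.} Let $H_{2\kappa}$ be the kernel of $e^{2\kappa\Delta}$ on $\T^2$, and let $\mu$ be the probability measure $H_{2\kappa}(x-x')\,dx\,dx'$. Since $F$ preserves measure,
\[
\int\frac{d\mu}{\dist(F^{-1}x,F^{-1}x')}\leq\frac1{\sqrt\kappa}+\|H_{2\kappa}\|_{L^\infty}\int_{|h|\leq\sqrt\kappa}\frac{dh}{|h|}\lesssim\frac1{\sqrt\kappa}\lesssim2^{C_0Ak_*}.
\]
Apply Lemma~\ref{lem:layer} to $\widetilde T_m,\dots,\widetilde T_1$ in this order, each time conditioning on the later shifts. With $\E$ denoting the expectation over the shifts, we obtain
\begin{equation}\label{eq:separation}
\E\int\frac{d\mu}{\dist(\Psi^{-1}x,\Psi^{-1}x')}\leq C\gamma^m2^{C_0Ak_*}+M\sum_{k\geq k_0}\gamma^{M(k-k_0)}2^{C_0Ak}\leq C_*.
\end{equation}
By \eqref{eq:choiceM}, the constant $C_*$ is finite and independent of $\kappa$, $n$ and $\zeta$.

\smallskip
\emph{Step 4: dissipation.} We treat four scalar data at once by setting
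\[
\rho_0(x)=(\cos2\pi x_1,\ \sin2\pi x_1,\ \cos2\pi x_2,\ \sin2\pi x_2),
\]
so that $|\rho_0(x)-\rho_0(x')|\geq4\,\dist(x,x')$. Let $W$ be a standard Brownian motion independent of the shifts. Take $\zeta=\sqrt{2\kappa}\,W$, and let $\Psi$ again be the flow map of $b^n(t,x+\zeta_t)$ at time $2$. Put $\theta=\rho_0\circ\Psi^{-1}$. By the Feynman-Kac formula, the viscous solution for $b^n$ satisfies $\rho^{\kappa,n}(2,x)=\E_W\,\theta(x-\zeta_2)$. Also $\rho^{\kappa,n}(3)=e^{\kappa\Delta}\rho^{\kappa,n}(2)$ and $\|\theta\|_{L^2}=\|\rho_0\|_{L^2}$. By convexity,
\begin{align*}
\|\rho_0\|_{L^2}^2-\|\rho^{\kappa,n}(3)\|_{L^2}^2&\geq\E_W\big(\|\theta\|_{L^2}^2-\|e^{\kappa\Delta}\theta\|^2_{L^2}\big)=\frac12\,\E_W\int|\theta(x)-\theta(x')|^2\,d\mu\\
&\geq8\,\E_W\int\dist(\Psi^{-1}x,\Psi^{-1}x')^2\,d\mu.
\end{align*}
The event $\{\sup_{[0,2]}|W|\leq1\}$ has a probability $c_W>0$, and \eqref{eq:separation} applies on it. Jensen's inequality shows that the expectation of the last line over the shifts is at least $8c_WC_*^{-2}$. For fixed $\kappa$, the energy estimate gives $\rho^{\kappa,n}(3)\to\rho^\kappa(3)$ in $L^2$ as $n\to\infty$. Therefore, for all small $\kappa$,
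\[
\E\Big[2\kappa\int_0^3\|\nabla\rho^\kappa\|_{L^2}^2\,dt\Big]=\E\big[\|\rho_0\|_{L^2}^2-\|\rho^\kappa(3)\|_{L^2}^2\big]\geq8c_WC_*^{-2}.
\]
These random variables are bounded by $\|\rho_0\|_{L^2}^2$. By the reverse Fatou lemma, there is a choice of the shifts for which their limit superior along $\kappa=1/j$ is positive. Fix this choice. Then (D) fails for one of the four components, which we now call $\rho_0$.

\smallskip
\emph{Step 5: conclusion.} Along a suitable sequence, $\rho^\kappa$ converges weakly at every time to a solution $\rho$ of \eqref{eq:TE} with $\|\rho(3)\|_{L^2}<\|\rho_0\|_{L^2}$. Extend $b$ and $\rho$ to $[3,6]$ by
\[
b(t,\cdot)=-b(6-t,\cdot),\qquad\rho(t,\cdot)=\rho(6-t,\cdot).
\]
Then $\rho$ is a solution on $[0,6]$ with $\rho(6)=\rho_0$. It is not renormalised, because $\int\rho^2$ is not constant. Continuing $\rho$ from time $3$ by mollification of $b$ gives another solution, whose $L^2$ norm at time $6$ is at most $\|\rho(3)\|_{L^2}$. Hence (U), (R) and (D) all fail on $[0,6]$. Finally, rescale time to $[0,T]$.
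\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Set $\lambda_k(\xi):=2^k\Omega_\xi(2^{-k})$ for $k\geq1$. This sequence is nondecreasing in $k$, and $0<\lambda_k\leq2^k$. The following lemma extracts the parameters of a cascade from the failure of \eqref{eq:domination}.

\begin{lem}\label{lem:duality}
Suppose that \eqref{eq:domination} fails for every Osgood modulus. Then there are $c>0$, $k_1\geq1$, and functions $\pi_k\geq0$ on $(0,1)$, $k\geq k_1$, such that
\[
\sum_k\pi_k\leq1,\qquad\delta_k:=\int_0^1\pi_k\,d\xi\geq c\,2^{-k},\qquad\lambda_k\geq\frac c{\delta_k}\ \text{ on }\{\pi_k>0\}.
\]
\end{lem}

\begin{proof}
Let $\mathcal V$ be the set of finitely supported probability vectors $(v_k)_{k\geq1}$, and define
\[
c_0:=\inf_{v\in\mathcal V}\int_0^1\max_kv_k\lambda_k\,d\xi.
\]
Suppose that $c_0=0$. Choose $v^{(j)}\in\mathcal V$ for which the integral is at most $2^{-j}$, and set $v=\sum_{j\geq1}v^{(j)}$. Then $g:=\sup_kv_k\lambda_k$ is integrable, $v$ is bounded by $1/\int\lambda_1$, and $\sum_kv_k=\infty$. By \eqref{eq:concave}, $\Omega_\xi(s)\leq\lambda_k(\xi)(s+2^{-k})$ for every $k$, so $\Omega_\xi\leq g(\xi)\,\omega_v$. Since $\omega_v$ is Osgood by \eqref{eq:omegav}, this contradicts the hypothesis. Hence $c_0>0$.

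Let $\mathcal H$ be the set of sequences of functions $h_k\geq0$ on $(0,1)$ with $\sum_kh_k\leq1$. It is convex, and compact for the product of the weak-$*$ topologies. The minimax theorem gives
\[
c_0=\inf_{v\in\mathcal V}\max_{h\in\mathcal H}\sum_kv_k\int h_k\lambda_k=\max_{h\in\mathcal H}\inf_k\int h_k\lambda_k.
\]
Fix a maximiser $h$. Put $h_{k,j}:=h_k\mathbf 1_{\{2^j\leq\lambda_k<2^{j+1}\}}$ for $j\geq0$, and note that $h_{k,j}=0$ for $j>k$. The sets $\{\lambda_k<1\}$ contribute at most $1$ to $\sum_k\int h_k\lambda_k$. Hence, for every $n$,
\begin{equation}\label{eq:count}
\sum_{j=0}^n2^j\sum_{k\leq n}\int h_{k,j}\geq\frac{c_0n-1}2.
\end{equation}

Let $c=c_0/8$. For each $j$, group the functions $h_{1,j},h_{2,j},\dots$ into consecutive portions of integral $c2^{-j}$, splitting a function into constant multiples of itself when necessary. After the functions with $k\leq n$ have been used, at most one portion is incomplete for each $j\leq n$. By \eqref{eq:count}, the number of complete portions is at least
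\[
\frac{c_0n-1}{2c}-(n+1)=3n-\frac4{c_0}-1,
\]
which is at least $n$ for $n\geq k_1$ if $k_1$ is large. Enumerate the portions as $\pi_1,\pi_2,\dots$ in order of completion. For $n\geq k_1$, the portion $\pi_n$ is a combination of functions $h_{k,j}$ with $k\leq n$ and a single $j\leq n$. Thus $\delta_n=c2^{-j}\geq c2^{-n}$, and $\lambda_n\geq2^j=c/\delta_n$ on $\{\pi_n>0\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If \eqref{eq:domination} holds, then $\mathcal M(\Omega)$ is bounded in $\dot M^{\omega,1}$ and Proposition~\ref{prop:WP} applies.

Otherwise, take $\pi_k$ and $\delta_k$ from Lemma~\ref{lem:duality}, and set $\ell_k=4^{-k}$, $J_k=1$, $\tau=\tau_*$. These parameters satisfy \eqref{eq:parameters}. By Proposition~\ref{prop:cascade}, it is enough to show that $\mathcal S\subset C\mathcal M(\Omega)$ for some $C$.

Using quantile functions, define $\varsigma\colon[0,1)\to(0,1)$ so that it sends Lebesgue measure on $I_k$ to $\pi_k\,d\xi$, and Lebesgue measure on the rest of $[0,1)$ to $(1-\sum_k\pi_k)\,d\xi$. Let $f$ and $t$ be as in \eqref{eq:snapshot}, and put
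\[
\sigma(x):=\varsigma\big((t-\tau_*(x))\bmod1\big).
\]
This map is measure-preserving. For almost every $x\in Z_k(t)$ we have $\pi_k(\sigma(x))>0$, and therefore, by \eqref{eq:concave},
\begin{equation}\label{eq:allowed}
\Omega_{\sigma(x)}(s)\geq\frac c{\delta_k}\min\{s,\ell_k\}\qquad\forall\,s\geq0.
\end{equation}
By \eqref{eq:modes}, a term of \eqref{eq:snapshot} with index $k$ changes by at most $C\delta_k^{-1}\min\{\dist(x,y),\ell_k\}$ between $x$ and $y$. At most two terms contribute to $f(x)-f(y)$, and each of them has $x$ or $y$ in its support, hence in its zone. So \eqref{eq:allowed} gives \eqref{eq:MOmega} up to the factor $C/c$.
\end{proof}

\section{Sharp thresholds and mixing}\label{sec:sharp}

\subsection{Embedding into Osgood-Sobolev spaces}
We treat the following two cases together:
\begin{itemize}
\item $X=\dot N^{\omega,p}$ with $1<p<\infty$, for which we set $\lambda_k=w_k$, $q=\infty$ and $r=p'$;
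\item $X=B^\omega_{p,q}$ with $p<\infty$ and \eqref{eq:technical}, for which we set $\lambda_k=k^\beta w_k$, with $\beta,r$ as in \eqref{eq:exponents}.
\end{itemize}
In both cases $1/r'+1/q\geq1/p$.

\begin{prop}\label{prop:embedding}
For every $N\in\N\cup\{\infty\}$ there is a sequence $v_k\geq0$ such that, with constants independent of $N$,
\[
\sup_kv_k\lesssim1,\qquad\sum_{k\leq N}v_k\gtrsim\Gamma_r(\lambda,N),\qquad\|f\|_{\dot M^{\omega_v,p}}\lesssim\|f\|_X\quad\forall f\in X.
\]
In particular, $X$ is well-posed if $\Gamma_r(\lambda,\infty)=\infty$.
\end{prop}

\begin{proof}
Let $K_n$ be as in \eqref{eq:Lorentz}, and consider only those $n$ with $K_n\geq1$, for which $\lambda_{K_n}<2^n$. We may assume that all $K_n$ are finite. Otherwise $N=\infty$, $\beta=0$ and $\omega(s)\lesssim s$. In that case we replace $\omega$ by $\omega_{1/2}$, which enlarges $X$ and keeps $\Gamma_r(\lambda,\infty)$ infinite.

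We first find functions $g_n\geq0$ such that
\begin{equation}\label{eq:blocks}
|f(x)-f(y)|\leq2^n\big(g_n(x)+g_n(y)\big)\big(\dist(x,y)+2^{-K_n}\big),\qquad\big\|(\|g_n\|_{L^p})_n\big\|_{\ell^q}\lesssim\|f\|_X.
\end{equation}
For $X=\dot N^{\omega,p}$, let $\tilde f$ be the mollification of $f$ at scale $2^{-K_n}$. Then
\[
\|\nabla\tilde f\|_{L^p}+2^{K_n}\|f-\tilde f\|_{L^p}\lesssim w_{K_n}\|f\|_X\leq2^n\|f\|_X.
\]
We take for $2^ng_n$ the sum of $2^{K_n}|f-\tilde f|$ and a multiple of the maximal function of $|\nabla\tilde f|$.

For $X=B^\omega_{p,q}$, we take for $2^ng_n$ the sum of $2^{K_n}|f-f^\leq_{K_n}|$ and the function given by Lemma~\ref{lem:LP}~a) with $K=K_n$. Write $2^k\|f_k\|_{L^p}=w_ke_k$, and let $\eps_m$ be the $\ell^q$ norm of $(e_k)$ over $K_{m-1}<k\leq K_m$. By H\"older's inequality, the $\ell^{\min\{p,2\}}$ norm of $(w_ke_k)$ over this range is at most $K_m^\beta w_{K_m}\eps_m\leq2^m\eps_m$. Using \eqref{eq:technical} for the high frequencies, we get
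\[
\|g_n\|_{L^p}\lesssim\sum_{m\leq n}2^{m-n}\eps_m+2^{-n}w_{K_n}\hat e_{K_n},\qquad\hat e_K:=\sum_{k>K}2^{-\nu(k-K)}e_k.
\]
For each $K$ we have $\sum_{n:K_n=K}2^{-n}w_K\leq2$. Young's inequality then bounds the $\ell^q$ norm of both terms by $C\|e\|_{\ell^q}$, which proves \eqref{eq:blocks}.

By duality and \eqref{eq:Lorentz}, there are $c_n\geq0$ with $\|c\|_{\ell^{r'}}\leq1$ and $\sum_nc_n2^{-n}K_n\gtrsim\Gamma_r(\lambda,N)$. This includes the case in which the right-hand side is infinite. Define
\[
v_k:=\sum_{m\,:\,K_m\geq k}2^{-m}c_m,\qquad\tilde c_n:=\sum_{m\geq n}2^{n-m}c_m,\qquad g:=\sup_n\tilde c_ng_n.
\]
Then $v_k\leq2/\lambda_1$ and $\sum_{k\leq N}v_k=\sum_mc_m2^{-m}K_m$. If $v_k>0$ and $n$ is the least index with $K_n\geq k$, then $v_k=2^{-n}\tilde c_n$. Hence \eqref{eq:blocks} gives
\[
|f(x)-f(y)|\leq\big(g(x)+g(y)\big)\frac{\dist(x,y)+2^{-k}}{v_k}.
\]
Take the infimum over $k$. Since $\|\tilde c\|_{\ell^{r'}}\leq2$ and $1/r'+1/q\geq1/p$, we conclude that
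\[
\|f\|_{\dot M^{\omega_v,p}}\leq\|g\|_{L^p}\leq\big\|(\tilde c_n\|g_n\|_{L^p})_n\big\|_{\ell^p}\lesssim\|f\|_X.
\]
The last assertion follows from \eqref{eq:omegav} and Proposition~\ref{prop:WP}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Lp}}
The next lemma chooses the time spent at each scale.

\begin{lem}\label{lem:durations}
Let $1<p<\infty$ and $N\in\N\cup\{\infty\}$, and assume $\Gamma:=\Gamma_{p'}(w,N)<\infty$. There are $\delta_k\geq(2k)^{-2}$, $k\leq N$, with $\sum_k\delta_k\leq1$ and the following property. If $f=\sum_{k\leq N}f^{(k)}$, where the terms have essentially disjoint supports and
\begin{equation}\label{eq:zonebounds}
\|\nabla f^{(k)}\|_{L^p}^p\lesssim\delta_k^{1-p},\qquad\|f^{(k)}\|_{L^\infty}\lesssim4^{-k}/\delta_k,
\end{equation}
then $\|f\|_{\dot N^{\omega,p}}\lesssim\Gamma$, with a constant independent of $N$.
\end{lem}

\begin{proof}
Let $K_n$ be as in \eqref{eq:Lorentz} with $\lambda=w$, and let $a_n=2^{-n}K_n$, so that $\|a\|_{\ell^{p'}}\sim\Gamma$. Set
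\[
\delta_k:=\frac1{2K_n}\left(\frac{a_n}{\|a\|_{\ell^{p'}}}\right)^{p'}+\frac1{4k^2}\qquad\text{for }K_{n-1}<k\leq K_n.
\]
The sum of the $\delta_k$ is at most $1/2+\pi^2/24<1$. Since $p'(p-1)=p$,
\[
\sum_{K_{n-1}<k\leq K_n}\delta_k^{1-p}\lesssim K_n^p(\Gamma/a_n)^p=2^{np}\Gamma^p.
\]
In this range $w_k\geq2^{n-1}$. Summing the geometric series gives $\sum_{j\leq\min\{k,N\}}\delta_j^{1-p}\lesssim\Gamma^pw_k^p$ for every $k\geq1$. For $2^{-k}<|h|\leq2^{1-k}$, use the gradient bound for the indices $j\leq k$ and the uniform bound for the others:
\[
\|f(\cdot+h)-f\|_{L^p}\lesssim2^{-k}\Gamma w_k+\sup_{j>k}j^24^{-j}\lesssim\Gamma\,\omega(|h|).
\]
The last step uses $\Gamma w_k\geq\Gamma w_1\geq1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Lp}]
The case $p=\infty$ is Theorem~\ref{thm:main} with $\Omega_\xi=\min\{\omega,1\}$. Let $p<\infty$. If \eqref{eq:test} holds, Proposition~\ref{prop:embedding} applies. If it fails, take $\delta_k$ from Lemma~\ref{lem:durations} with $N=\infty$, and set $\ell_k=4^{-k}$, $J_k=1$, $\tau=\tau_*$. Then \eqref{eq:parameters} holds. By \eqref{eq:modes} and $|Z_k(t)|\leq\delta_k$, the part of \eqref{eq:snapshot} with index $k$ satisfies \eqref{eq:zonebounds}. Hence $\mathcal S$ is bounded in $\dot N^{\omega,p}$, and Proposition~\ref{prop:cascade} concludes the proof.
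\end{proof}

\subsection{Proof of Theorem~\ref{thm:Besov}}
\begin{proof}[Proof of Theorem~\ref{thm:Besov}]
For $p<\infty$, well-posedness follows from Proposition~\ref{prop:embedding}. For $p=\infty$ we use the inclusion $B^\omega_{\infty,q}\subset B^\omega_{\tilde p,q}$. If $q<\infty$, the choice $\tilde p=\max\{q,2\}$ leaves $\beta$ and $r$ unchanged. If $q=\infty$ and \eqref{eq:Besovtest} fails for some $r>1$, then by \eqref{eq:condensation} it fails for all smaller exponents, and we take $2\leq\tilde p<\infty$ with $\tilde p'\leq r$.

Now assume \eqref{eq:Besovtest}. By \eqref{eq:condensation}, the sequence $a_n:=2^{n(1-\beta)}/w_{2^n}$ belongs to $\ell^r$. Put $m_n:=2^{-n}+a_n^r$, omitting the second term if $r=\infty$. For $2^n\leq k<2^{n+1}$, set $\delta_k:=2^{-n}m_n$ and
\[
(\ell_k,J_k):=\begin{cases}(2^{-k},1)&\text{if }\min\{p,q\}\leq2,\\(2^{-2^n},2^n)&\text{if }\min\{p,q\}>2,\end{cases}
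\qquad\tau:=\begin{cases}0&\text{if }q\leq p,\\\tau_*&\text{if }q>p.\end{cases}
\]
We have $\delta_k\geq k^{-2}$, $2^{J_k}/\ell_k\leq4^k$ and $\sum_nm_n<\infty$. Thus \eqref{eq:parameters} holds once finitely many $n$ are discarded. By Proposition~\ref{prop:cascade}, it remains to show that $\mathcal S$ is bounded in $B^\omega_{p,q}$.

Let $f\in\mathcal S$. Split each vortex into its modes, and let $f^{(i)}$ collect the modes with $2^{-j}\ell_k=2^{-i}$. The vortices with $2^n\leq k<2^{n+1}$ produce only indices $2^n<i\leq2^{n+1}$. Let $J$ be their common value of $J_k$. By \eqref{eq:modes}, Lemma~\ref{lem:LP}~b) applies with
\[
\eta_i=C\,\frac{2^n}{m_n}\,J^{-1/2}\,\big\|\mathbf 1_{\{f^{(i)}\neq0\}}\big\|_{L^p}.
\]
The table gives upper bounds, in this range of $i$, for the number of nonzero $f^{(i)}$ and for the measure of the support of each.
\begin{center}
\renewcommand{\arraystretch}{1.2}
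\begin{tabular}{l|c|c|c|c}
case & $\beta$ & $J$ & number & measure\\\hline
$q\leq\min\{p,2\}$ & $0$ & $1$ & $1$ & $1$\\
$2<q\leq p$ & $1/2-1/q$ & $2^n$ & $2^n$ & $1$\\
$p<q$, $p\leq2$ & $1/p-1/q$ & $1$ & $2^n$ & $2^{-n}m_n$\\
$2<p<q$ & $1/2-1/q$ & $2^n$ & $2^n$ & $m_n$
\end{tabular}
\end{center}
Let $E_n$ be the $\ell^q$ norm of $(\eta_i/w_i)$ over $2^n<i\leq2^{n+1}$. In the first two cases, $E_n\lesssim a_n/m_n\leq1$ because $r=1$, and at most one $E_n$ is nonzero because $\tau=0$. In the last two cases, $E_n\lesssim a_nm_n^{-1/p'}$ and $1/r=1/p'+1/q$. For $r<\infty$ this gives $E_n\lesssim a_n^{r/q}$. For $r=\infty$ we have $(p,q)=(1,\infty)$ and $E_n\lesssim a_n$. In every case $\|(E_n)_n\|_{\ell^q}\lesssim1$, as required.
\end{proof}

\subsection{Optimal mixing rates}
\begin{proof}[Proof of Theorem~\ref{thm:mixing}]
Note that $\Gamma(N)=\Gamma_{p'}(w,N)$.

a) Put $B=\int_0^t\|b(s,\cdot)\|_{\dot N^{\omega,p}}\,ds$. Mollification does not increase $B$. By Propositions~\ref{prop:WP} and~\ref{prop:embedding}, we may therefore assume that $b$ is smooth in space, with flow $X_t$. Fix $N\in\N$ and $0<|h|\leq2^{-N}$, and take $v$ from Proposition~\ref{prop:embedding}. Apply Proposition~\ref{prop:WP}~a) to the two trajectories that end at $x$ and $x+h$, with $x$ uniformly distributed. This gives
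\[
\int_{\T^d}\left|\int_{|h|}^{D_h(x)}\frac{ds}{\omega_v(s)}\right|dx\lesssim B,\qquad D_h(x):=\dist\big(X_t^{-1}(x+h),X_t^{-1}(x)\big).
\]
For $0<\eta<1$, \eqref{eq:omegav} then yields
\[
|\{D_h\geq\eta\}|\leq\frac{CB}{c\,\Gamma(N)-C\log(1/\eta)}
\]
whenever the denominator is positive. Choose a Lipschitz function $\tilde\rho_0$ with $\|\tilde\rho_0-\rho_0\|_{L^2}\leq\frac18\|\rho_0\|_{L^2}$. Since the flow preserves measure,
\[
\|\rho(t,\cdot+h)-\rho(t,\cdot)\|_{L^2}\leq\tfrac14\|\rho_0\|_{L^2}+\eta\operatorname{Lip}(\tilde\rho_0)+2\|\tilde\rho_0\|_{L^\infty}|\{D_h\geq\eta\}|^{1/2}.
\]
Fix $\eta$ small in terms of $\rho_0$. Let $N$ be the least integer with $\Gamma(N)\geq C(1+B)$, where $C=C(\rho_0,\omega,p)$ is large. The right-hand side is then at most $\frac12\|\rho_0\|_{L^2}$. Average in $h$ against a nonnegative mollifier $\varphi_N$ at scale $2^{-N}$. Since $\|\rho(t)\|_{L^2}=\|\rho_0\|_{L^2}$, we obtain
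\[
\tfrac12\|\rho_0\|_{L^2}\leq\|\rho(t)*\varphi_N\|_{L^2}\lesssim2^N\|\rho(t)\|_{\dot H^{-1}},
\]
which is the claim.

b) By \emph{step $k$} we mean the application of the rescaled field of Lemma~\ref{lem:ACM} in every dyadic square of side $4^{-k}$. It takes $\bar\rho(4^k\cdot)$ to $\bar\rho(4^{k+1}\cdot)$.

Given $4\leq N'\leq N$, take $\delta_k$ from Lemma~\ref{lem:durations}, and define $I_k$ and $Z_k(t)$ as before with $\tau=\tau_*$. For $N'\leq k\leq N$, perform step $k$ in the square with centre $z$ while $t-\tau_*(z)$ lies in the middle third of $I_k$. On this square,
\[
|\tau_*-\tau_*(z)|\leq4^{-k}\leq\frac1{12k^2}\leq\frac{\delta_k}3.
\]
So the square lies in $Z_k(t)$ while it is active. In particular, it stops before any of its sub-squares starts. The steps $N',\dots,N$ are therefore performed correctly by time $2$, and \eqref{eq:zonebounds} holds. By Lemma~\ref{lem:durations}, the field has semi-norm $\lesssim\Gamma(N)$. After slowing it down by the factor $\Gamma(N)$, these steps take time $2\Gamma(N)$, and the field is bounded in $L^\infty\cap\dot N^{\omega,p}$ independently of $N$.

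Let $N_j$ be the least integer with $\Gamma(N_j)\geq2^j$, for $j$ so large that $2^j>\Gamma(4)$. Since $\Gamma(N+1)\leq2\Gamma(N)$, we have $\Gamma(N_j)\leq2^{j+1}$. Start from $\rho_0=\bar\rho(4^4\cdot)$. Perform the steps up to the first $N_j$ as above, then the remaining steps up to $N_{j+1}$, and so on. By time $2^{j+3}$, all steps up to $N_j$ are complete. From then on, $\rho(t)$ has mean zero on every dyadic square of side $4^{-N_j}$, so the Poincar\'e inequality gives
\[
\|\rho(t)\|_{\dot H^{-1}}\lesssim4^{-N_j}\leq\Phi(2^j)\leq\Phi(t/16)\qquad\text{for }2^{j+3}\leq t\leq2^{j+4}.
\]
The initial time interval is covered by increasing the constant.
\end{proof}

\appendix
\section{Well-posedness with an integrable weight}\label{app}

\begin{proof}[Proof of Proposition~\ref{prop:WP}]
a) For $\eps>0$ and almost every $t$,
\[
\E\left|\frac d{dt}\int_0^{\dist(X_t,Y_t)}\frac{ds}{\omega(s)+\eps}\right|\leq\E\,\frac{|b(t,X_t)-b(t,Y_t)|}{\omega(\dist(X_t,Y_t))+\eps}\leq2LA(t).
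\]
Here we used that $X_t$ and $Y_t$ have densities at most $L$, and hence avoid any given null set almost surely. Integrate in time and let $\eps\to0$.

b) Solutions exist by mollification of $b$ and weak compactness. Let $\rho^1,\rho^2$ be two solutions with the same datum. After adding a constant and normalising, we may assume that they are probability densities. By the superposition principle \cite[Theorem 3.4]{Amb08}, there are random integral curves $X,Y$ of $b$ such that $X_t$ and $Y_t$ have densities $\rho^1(t)$ and $\rho^2(t)$ for every $t$. Couple them so that $X_0=Y_0$. Part a) and Osgood's condition force $X_t=Y_t$ almost surely. This proves (U).

By uniqueness, the solutions $\rho^n$ for the mollified vector fields converge weakly to $\rho$ at every time, so $\|\rho(t)\|_{L^2}\leq\|\rho_0\|_{L^2}$. The time-reversed field satisfies the same hypotheses, which gives the opposite inequality. Hence the $L^2$ norm is conserved and $\rho^n(t)\to\rho(t)$ strongly. Passing to the limit in the equation for $F(\rho^n)$ proves (R).

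Finally, $\rho^\kappa(T)$ also converges weakly to $\rho(T)$. Thus $\liminf_{\kappa\to0}\|\rho^\kappa(T)\|_{L^2}\geq\|\rho_0\|_{L^2}$, and the energy identity gives (D).
\end{proof}

\end{document}
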